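\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\epsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title[Periodic vacuum spacetimes on product spaces]
{Time-periodic solutions of the Einstein vacuum equations on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct gravitational geons on $\R^{1+3}\times\T^3$: smooth, geodesically complete vacuum spacetimes which are flat at spatial infinity, periodic in time and not stationary. They can be taken arbitrarily close to the flat metric, which is therefore not asymptotically stable under perturbations of small energy. The construction extends to $\R^{1+3}\times M\times\T^2$ when $M$ has a parallel spinor and a suitable involution.
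\end{abstract}
\maketitle

\section{Introduction}
Wheeler \cite{Wh} gave the name \emph{geon} to a wave held together by its own gravity, and Brill and Hartle \cite{BH} built an approximate one out of gravitational waves alone. An exact gravitational geon would be a smooth, complete, asymptotically flat solution of
\begin{equation}\label{vac}
\Ric(g)=0
\end{equation}
which is periodic in time but not stationary. On $\R^{1+3}$ no such solution is expected, because periodic motion radiates. Indeed, under suitable asymptotic assumptions a periodic vacuum spacetime is stationary near infinity (see \cite{GS,BST} and, without analyticity, \cite{AS}). The periodic asymptotically flat solutions constructed in \cite{BW,CS} contain a massive matter field.

On the product of Minkowski space $\R^{1+n}$ with a compact Ricci-flat manifold, the rigorous theory has concentrated on dispersion. Andersson, Blue, Wyatt and Yau \cite{ABWY} proved stability for $n\geq9$ and conjectured it for $n=3$, and Huneau, Stingo and Wyatt \cite{HSW} proved it for $\R^{1+3}\times\T$. Both results ask for well localized data. For $\R^{1+3}$ itself much less decay is enough, by the work of Bieri \cite{Bi} and Shen \cite{Sh1,Sh2}.

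This leaves two questions. Do exact geons exist on a product space? Does every perturbation of small energy disperse? For the first, the closest result we know is numerical: Dias, Ishii, Murata, Santos and Way \cite{DIMSW} found geons on $\R^{1+4}\times\T$. We are not aware of a rigorous construction. We show here that, with three noncompact space dimensions, the first answer is yes and the second is no.

We borrow our method from Tzvetkov and Visciglia \cite{TV}. They treat the nonlinear Schr\"odinger equation on $\R^n\times M$ as an equation on $\R^n$ with values in a Sobolev algebra on $M$. Their linear estimate is a Euclidean one which is uniform in the eigenvalues of $M$ and is then summed over the spectrum. We do the same for a resolvent. The resulting bound survives when the $\R^3$ variable is stretched, and this allows us to perturb from a nonrelativistic limit.

Let $\T=\R/2\pi\mathbb Z$ and let $\hat g$ be the flat metric on $\R_t\times\R_x^3\times\T^3$. We write $\nabla$ for its connection and $\nabla'$ for derivatives along $t$ and the compact factor. Tensors are measured with $\hat g+2dt^2$, and $\jp x=(1+|x|^2)^{1/2}$.

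\begin{thm}\label{torus}
For every integer $m\geq0$ there are $\ep_0,C>0$ such that, for $0<\ep<\ep_0$, equation \eqref{vac} has a smooth solution $g_\ep$ on $\R^{1+3}\times\T^3$ with the following properties.
\begin{itemize}
\item[(i)] $g_\ep$ is periodic in $t$ and not flat. No region $\{|x|>R\}$ carries a timelike Killing field.
\item[(ii)] $g_\ep$ is geodesically complete, and the level sets of $t$ are Cauchy hypersurfaces.
\item[(iii)] For $|\alpha|+j\leq m$,
$$|\partial_x^\alpha\nabla'^j(g_\ep-\hat g)|\leq C\ep^{2+|\alpha|}\jp{\ep x}^{-1-|\alpha|}.$$
As $|x|\to\infty$, $(g_\ep)_{tt}=-1+2\mathfrak m_\ep|x|^{-1}+o(|x|^{-1})$ with $\ep/C\leq\mathfrak m_\ep\leq C\ep$.
\end{itemize}
Moreover, for every $0\leq\theta<1/2$,
\begin{equation}\label{small}
\sup_t\sum_{|\alpha|+j\leq m}\big\|\jp x^{\theta+|\alpha|}\partial_x^\alpha\nabla'^j\nabla g_\ep\big\|_{L^2(\R^3\times\T^3)}\leq C_\theta\,\ep^{\frac12-\theta}.
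\end{equation}
\end{thm}

\begin{remark}
By (i), the conclusion of \cite{AS} fails in the presence of compact dimensions. Also, the curvature of $g_\ep$ does not decay in time. Hence $\hat g$ is not asymptotically stable in the norm \eqref{small}, for any $m$ and any $\theta<1/2$. On metrics which do not depend on the compact variables, the norm with $\theta=0$ is of the type under which Minkowski space is stable \cite{Bi}. There is no conflict with \cite{HSW}, whose hypotheses include smallness in such a norm with $\theta>1/2$, after removal of the mass term.
\end{remark}

The solutions are built as follows. We split $\T^3=\T_y\times\T^2_z$ and excite a wave which stands in $y$ and whose polarization rotates uniformly in the $z$ plane. The rotation prevents higher harmonics in time. The amplitude is odd in $y$, which prevents any coupling to the massless mode with the same polarization. Thus nothing is radiated. The lowest mode in $y$ behaves as a massive field bound by its Newtonian attraction, and to leading order it solves the Choquard equation.

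Several ingredients have precedents. A rotating polarization was used in the numerical work \cite{GIM} on the AdS soliton. Perturbation from the Choquard ground state was used for the Einstein--Dirac system in \cite{RN,St}. Static metrics on product spaces were computed in the DeTurck gauge in \cite{HKW}.

The circle $\T_y$ can be replaced by a curved manifold. In the next statement $\hat g$ is the product metric.

\begin{thm}\label{curved}
Let $(M,k)$ be a closed connected spin manifold with a nonzero parallel spinor. Let $\sigma\neq\mathrm{id}$ be an isometric involution of $M$ which fixes no nonzero parallel vector field. Then for every $m\geq0$ and all small $\ep>0$, equation \eqref{vac} has a smooth solution $g_\ep$ on $\R^{1+3}\times M\times\T^2$ satisfying {\rm(i)}, {\rm(ii)} and {\rm(iii)}.
\end{thm}

The condition on vector fields is empty if $M$ is simply connected. For example, $M$ may be the Fermat quartic surface or quintic threefold, with its Ricci-flat metric in the hyperplane class, and $\sigma$ may exchange two coordinates. The new difficulty in Theorem~\ref{curved} is that the relevant eigenvalue of $M$ can be multiple. We overcome it by a variational reduction in the spirit of \cite{AB}.

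The factor $\T^2$ is essential to our argument, so we obtain nothing on $\R^{1+3}\times\T$. We also do not study the stability of the geons.

Section~\ref{lin} contains the resolvent inequality and the product estimates. In Section~\ref{sec3} we derive an elliptic system and prove Theorem~\ref{torus}. Theorem~\ref{curved} is proved in Section~\ref{sec4}.

\section{A resolvent type inequality}\label{lin}
Let $(M,k)$ be a closed connected Riemannian manifold and fix an integer $s\geq m+\dim M+4$. Functions on $\R^3_X\times M_y$ may be tensor valued; Cartesian components along $\R^{1+3}$ are treated as scalars. We write $\Delta=\Delta_X$ and set
$$
\|f\|_{\HH_\beta}^2=\sum_{|\alpha|\leq s}\big\|\jp X^{\beta+|\alpha|-\frac32}\partial_X^\alpha f\big\|^2_{L^2_XH^s_y}.
$$
If $\Omega_0=\{|X|<2\}$ and $\Omega_j=\{1/2<|X|<2\}$ for $j\geq1$, then
\begin{equation}\label{dyadic}
\|f\|_{\HH_\beta}^2\simeq\sum_{j\geq0}2^{2j\beta}\|f(2^j\cdot)\|^2_{H^s(\Omega_j;H^s_y)}.
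\end{equation}
The Sobolev embedding therefore gives
\begin{equation}\label{point}
|\partial_X^\alpha\nabla_y^lf|\leq C\jp X^{-\beta-|\alpha|}\|f\|_{\HH_\beta},\qquad|\alpha|+l\leq m+2 .
\end{equation}
Let $\nabla_\ep=(\ep\partial_X,\nabla_y)$. The following is the counterpart of \cite[Proposition 2.1]{TV}.

\begin{prop}\label{resolvent}
Let $B$ be the sum of $\nabla_y^*\nabla_y$ and a smooth symmetric endomorphism of a tensor bundle over $M$. Let $\mathsf V\subset L^2(M)$ be a closed subspace spanned by eigenfunctions of $B$ with positive eigenvalues. If $0<\ep\leq1$ and $F\in\HH_\beta$ takes values in $\mathsf V$, then $(B-\ep^2\Delta)f=F$ has a unique solution $f\in\HH_\beta$ with values in $\mathsf V$, and
\begin{equation}\label{res}
\sum_{j\leq2}\|\nabla_\ep^jf\|_{\HH_\beta}\leq C\|F\|_{\HH_\beta},
\end{equation}
where $C$ does not depend on $\ep$.
\end{prop}

\begin{proof}
We first prove a Euclidean estimate. Let $\rho=\jp X^a$ with $a\in\R$, let $0<\tau\leq\tau_0$, and let $f=(1-\tau^2\Delta)^{-1}F$. We claim that
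\begin{equation}\label{scalar}
\|\rho f\|_{L^2}+\tau\|\rho\,\partial f\|_{L^2}+\tau^2\|\rho\,\partial^2f\|_{L^2}\leq C(a,\tau_0)\|\rho F\|_{L^2}.
\end{equation}
Indeed, $f$ is the convolution of $F$ with $\tau^{-3}Y(\cdot/\tau)$, where $Y=e^{-|X|}/4\pi|X|$. Both $Y$ and $\partial Y$ are integrable against polynomial weights, and $\rho(X)\leq C\rho(X')\jp{X-X'}^{|a|}$. Young's inequality then bounds the first two terms. Next,
$$\tau^2\Delta(\rho f)=\rho(f-F)+2\tau^2\partial\rho\cdot\partial f+\tau^2f\Delta\rho .$$
The right side has been bounded in $L^2$, so the Plancherel identity in $X$ bounds the third term.

Now let $\varphi_j$ be an orthonormal basis of $\mathsf V$ with $B\varphi_j=\lambda_j\varphi_j$. The spectrum is discrete, so $\inf\lambda_j>0$. For $f=\sum f_j\varphi_j$ and $F=\sum F_j\varphi_j$ the equation reads
$$(1-\tau_j^2\Delta)f_j=\lambda_j^{-1}F_j,\qquad\tau_j=\ep\lambda_j^{-1/2}.$$
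It has a unique tempered solution. Applying \eqref{scalar} to $\partial^\alpha f_j$, with $a=\beta+|\alpha|-3/2$, we get
$$\sum_{i\leq2}\lambda_j^{1-i/2}\ep^i\|\rho\,\partial^i\partial^\alpha f_j\|_{L^2}\leq C\|\rho\,\partial^\alpha F_j\|_{L^2}$$
uniformly in $j$ and $\ep$. We multiply by $\lambda_j^{s/2}$ and sum the squares over $j$. Since $\|\sum c_j\varphi_j\|^2_{H^l}\simeq\sum\lambda_j^l|c_j|^2$, this is \eqref{res}.
\end{proof}

For the zero modes we use McOwen's theorem \cite{Mc}. Consider functions with values in a finite dimensional space, and let $\mathcal U_\beta$ have the norm $\sum_{j\leq2}\|\partial_X^jf\|_{\HH_{\beta+j}}$. Then $\Delta:\mathcal U_\beta\to\HH_{\beta+2}$ is an isomorphism for $0<\beta<1$. For $1<\beta<2$ it is an isomorphism onto the functions of integral zero. Since $-\Delta\jp X^{-1}=3\jp X^{-5}$ has integral $4\pi$, it follows that
\begin{equation}\label{tail}
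\Big\|(-\Delta)^{-1}F-\frac{1}{4\pi\jp X}\int F\,dX\Big\|_{\mathcal U_{5/4}}\leq C\|F\|_{\HH_{13/4}} .
\end{equation}

\begin{prop}\label{product}
We have $\|f_1f_2\|_{\HH_{\beta_1+\beta_2}}\leq C\|f_1\|_{\HH_{\beta_1}}\|f_2\|_{\HH_{\beta_2}}$. If $a(y,\cdot)$ is smooth near the origin, then $f\mapsto a(\cdot,f)-a(\cdot,0)$ is a smooth map from a small ball of $\HH_0$ to $\HH_0$, with bounded derivatives.
\end{prop}

\begin{proof}
The space $H^s_y$ is an algebra, and $f\mapsto a(\cdot,f)$ is smooth with bounded derivatives on a small ball of it. Apply the Leibniz and chain rules in $X$ and take the $H^s_y$ norm. One is left with products of functions $\|\partial_X^\alpha f_i\|_{H^s_y}$ with at most $s$ derivatives in total. Since $s\geq2$, the H\"older and Sobolev inequalities bound these products in $L^2(\Omega_j)$. Both statements now follow from \eqref{dyadic}.
\end{proof}

\section{Proof of Theorem \ref{torus}}\label{sec3}
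Most of this section will be used again, so we work on a Ricci-flat manifold $(M,k)$ with an isometric involution $\sigma\neq\mathrm{id}$. Let $\Delta_L=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz Laplacian on symmetric $2$-tensors, and let $\NN_0$ be the space of $\sigma$-invariant elements of its kernel. We assume:
\begin{itemize}
\item[(H1)] $\Delta_L\geq0$, and $\sigma$ fixes no nonzero parallel vector field.
\item[(H2)] There is a smooth family of $\sigma$-invariant Ricci-flat metrics $k_\phi=k+\phi+O(|\phi|^2)$, defined for small $\phi\in\NN_0$, such that the identity map $(M,k_\phi)\to(M,k)$ is harmonic.
\end{itemize}
Both hold for $M=\T$ and $\sigma(y)=-y$, with $k_\phi=k+\phi$.

Every $\phi\in\NN_0$ has constant trace and zero divergence. Indeed, $\Delta_L$ commutes with these two operations, so $\tr\phi$ is harmonic and $\dv\phi$ is parallel; and a divergence is orthogonal to parallel forms.

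Let $\hat G=-dt^2+dx^2+k$ on $\R^{1+3}\times M$. We consider metrics $G$ close to $\hat G$ which are invariant under time translations, under $t\mapsto-t$, under $O(3)$ and under $\sigma$. We also consider real functions $\psi(x,y)$ which are radial in $x$ and odd under $\sigma$. All function spaces below are restricted by these symmetries. For $\omega>0$ set $N^2=-G_{tt}$ and
$$
S=d\psi\otimes d\psi+\omega^2\sinh^2\!\psi\,dt^2,\qquad
D=\Box_G\psi+\omega^2N^{-2}\sinh\psi\cosh\psi .
$$
On $\R^{1+3}\times M\times\T^2_z$ we define
\begin{equation}\label{ansatz}
g=G+\gamma_{pq}\,dz^pdz^q,\qquad\gamma=e^{\psi J},\qquad
J=\begin{pmatrix}\cos\omega t&\sin\omega t\\ \sin\omega t&-\cos\omega t\end{pmatrix}.
\end{equation}

\begin{prop}\label{reduction}
If $2\Ric(G)=S$ and $D=0$, then $\Ric(g)=0$.
\end{prop}

\begin{proof}
Capital indices refer to $\R^{1+3}\times M$. Since $\det\gamma=1$, the standard formulas for a metric with flat fibres give $\Ric(g)_{Ip}=0$ and
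$$
\Ric(g)_{IK}=\Ric(G)_{IK}-\tfrac14\tr(\gamma^{-1}\partial_I\gamma\,\gamma^{-1}\partial_K\gamma),\qquad
\Ric(g)_{pq}=-\tfrac12\big(\gamma\dv_G(\gamma^{-1}d\gamma)\big)_{pq}.
$$
We have $J^2=1$, $JJ'=-J'J$, $J'^2=\omega^2$ and $J''=-\omega^2J$. Hence
$$\gamma^{-1}d\gamma=J\,d\psi+\sinh\psi\,(\cosh\psi-J\sinh\psi)J'\,dt,$$
from which
\begin{equation}\label{trace}
\tr(\gamma^{-1}d\gamma\otimes\gamma^{-1}d\gamma)=2S,\qquad\dv_G(\gamma^{-1}d\gamma)=DJ .
\end{equation}
The proposition follows.
\end{proof}

We fix the gauge in a way which keeps the problem variational. From now on $\nabla$ is the connection of $\hat G$. Let $\Gamma$ be the difference of the connections of $G$ and $\hat G$, let $W^K=G^{IL}\Gamma_{IL}^K$, and let $\nu$ be the ratio of the two volume forms. Consider the first order Lagrangian
$$
\Lambda=\nu\Big(G^{IL}\big(\Gamma^K_{IH}\Gamma^H_{LK}-\Gamma^K_{IL}\Gamma^H_{KH}\big)-\tfrac12G(W,W)-\tfrac12\tr_GS\Big).
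$$
Its first term differs from $\nu$ times the scalar curvature of $G$ by a divergence. Write $\overline T=T-\frac12(\tr_GT)G$. Under a variation $\dot G$, the field $W$ changes by $\dv_G\overline{\dot G}$ plus a term bilinear in $\Gamma$ and $\dot G$. Hence, for variations which do not depend on $t$,
\begin{equation}\label{variation}
\dot\Lambda=\nu\Big(\tfrac12\jp{\overline{\EE+S},\dot G}_G+D\dot\psi\Big)
+\nabla_I\Big(\frac{\partial\Lambda}{\partial\nabla_IG}\dot G+\frac{\partial\Lambda}{\partial\nabla_I\psi}\dot\psi\Big),
\end{equation}
where
$$\EE=-2\Ric(G)+\mathcal L_WG+\mathcal K$$
and $\mathcal K$ is bilinear in $W$ and $\Gamma$, with coefficients smooth in $G$. The operator $\EE$ commutes with the isometries of $\hat G$. Apart from $\mathcal K$ it is the Ricci--DeTurck operator, so its principal part is $G^{IL}\nabla_I\nabla_L$. We shall solve
\begin{equation}\label{system}
\EE+S=0,\qquad D=0,
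\end{equation}
which is an elliptic system on $\R^3\times M$, and then show that $W=0$.

The linearization of $\EE$ at $\hat G$ is $\Delta_x-A$. Here $A$ acts as $-\Delta_y$ on the $dt^2$ and $dx\,dx$ components, as $\nabla_y^*\nabla_y$ on the $dx\,dy$ components, and as $\Delta_L$ on the $dy\,dy$ components. By (H1), $A\geq0$, and its kernel $\NN$ on $\sigma$-invariant tensors consists of the elements
$$u=u_{tt}\,dt^2+u_{ij}\,dx^idx^j+\phi,\qquad\phi\in\NN_0,$$
with $u_{tt}$ and $u_{ij}$ constant on $M$. In particular they have no $dx\,dy$ component. Let $P$ be the $L^2(M)$ projection onto $\NN$, and put
$$G_u=\hat G+u_{tt}\,dt^2+u_{ij}\,dx^idx^j+(k_\phi-k).$$
By (H2), $W$ and $\EE$ vanish at $G_u$ when $u$ does not depend on $x$.

Let $\lambda>0$ be the lowest eigenvalue of $-\Delta_y$ on odd functions. Let $E$ be its odd eigenspace, with the $L^2(M)$ norm, and let $\Pi$ be the projection onto $E$. For $\xi,\eta\in E$ and $U\in\NN$ define $b(\xi,\eta)\in\NN$ and $b^*(U):E\to E$ by
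$$
b(\xi,\eta)=P\big(\lambda\xi\eta\,dt^2+\tfrac12(d\xi\otimes d\eta+d\eta\otimes d\xi)\big),\qquad
\jp{b^*(U)\xi,\eta}=\jp{U,b(\xi,\eta)} .
$$
Note that $b(\xi,\xi)_{tt}=\lambda|\xi|^2/\mathrm{vol}(M)$.

We take $X=\ep x$ and look for a solution of the form
\begin{equation}\label{scaling}
G=G_u+v,\quad u=\ep^2U(X),\quad v=\ep^3V(X,y),\quad\psi=\ep^2(Q+\ep Z)(X,y),
\end{equation}
with $\omega^2=\lambda-\ep^2$. The unknown $w=(U,V,Q,Z)$ belongs to the Banach space $\mathcal X$ defined as follows: $U$ takes values in $\NN$, $Q$ takes values in $E$, $PV=0$, $\Pi Z=0$, and
$$
\|w\|_{\mathcal X}=\|U\|_{\mathcal U_{3/4}}+\sum_{j\leq2}\Big(\|\partial_X^jQ\|_{\HH_{5/2}}+\|\nabla_\ep^jV\|_{\HH_{5/2}}+\|\nabla_\ep^jZ\|_{\HH_{5/2}}\Big).
$$

\begin{prop}\label{expansion}
For $w$ in a bounded subset of $\mathcal X$ and $\ep$ small,
\begin{align*}
\ep^{-4}P(\EE+S)&=\Delta U+b(Q,Q)+\ep R_1,\\
\ep^{-3}(1-P)(\EE+S)&=(\ep^2\Delta-A)V+\ep R_2,\\
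\ep^{-4}\Pi D&=\Delta Q-Q+b^*(U)Q+\ep R_3,\\
\ep^{-3}(1-\Pi)D&=(\ep^2\Delta+\Delta_y+\lambda)Z+\ep R_4 .
\end{align*}
Here $R_1$ is a smooth function of $w$ with values in $\HH_{13/4}$, and $R_2,R_3,R_4$ are smooth with values in $\HH_{5/2}$. They and their first derivatives are bounded uniformly in $\ep$.
\end{prop}

\begin{proof}
In this proof a \emph{combination} is a linear combination with coefficients smooth in $(y,u,v)$, and $\partial=\partial_x$. Since $\EE$ is linear in $\nabla^2G$ and quadratic in $\nabla G$, the tensor $\EE(G_u+v)$ is a combination of
$$1,\quad\partial u,\quad\nabla v,\quad\partial u\,\partial u,\quad\partial u\,\nabla v,\quad\nabla v\,\nabla v,\quad\partial^2u,\quad\nabla^2v .$$
We use three facts about it. First, the coefficient of $1$ vanishes at $v=0$, because $\EE(G_u)=0$ for constant $u$. Second, its linear part is $\Delta_xu+(\Delta_x-A)v$. Third, at $v=0$ the term linear in $\partial u$ has only $dx\,dy$ components. To see this, note that $x\mapsto-x$ commutes with $\EE$ and pulls $G_{u(x)}$ back to $G_{u(-x)}$, so all other components are even in $\partial u$. Taylor's formula now gives
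$$\EE=\Delta_xu+(\Delta_x-A)v+\mathcal R_0+\mathcal R_1,\qquad P\mathcal R_0=0,$$
where $\mathcal R_0$ is a combination of $u\,\partial u$, and $\mathcal R_1$ is a combination of
$$u\,\partial^2u,\qquad\partial u\,\partial u,\qquad\partial^iu\,\nabla^jv,\qquad\nabla^iv\,\nabla^jv\qquad(0\leq i,j\leq2).$$
As functions of $(X,y)$, and for $j\leq2$, we have
$$\partial^ju\in\ep^{2+j}\HH_{3/4+j},\qquad\nabla^jv\in\ep^3\HH_{5/2},\qquad\nabla^j\psi\in\ep^2\HH_{5/2},$$
while $\partial\psi$ and $\partial\nabla\psi$ lie in $\ep^3\HH_{5/2}$. By Proposition~\ref{product}, $\mathcal R_0\in\ep^5\HH_{5/2}$, $\mathcal R_1\in\ep^5\HH_{13/4}$ and
$$S-\ep^4(\lambda Q^2dt^2+d_yQ\otimes d_yQ)\in\ep^5\HH_5 .$$
This proves the first two formulas.

Next, $W$ vanishes at $G_u$ for constant $u$, so it is a combination of $\partial u$, $v$ and $\nabla v$. Hence $W\in\ep^3\HH_{7/4}$. We also have
$$\Box_G\psi=G^{IL}\nabla_I\nabla_L\psi-W^I\partial_I\psi,\qquad G^{IL}-\hat G^{IL}+u^{IL}\in\ep^3\HH_{3/4}.$$
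Therefore, modulo $\ep^5\HH_{5/2}$ and with $a,c$ denoting indices on $M$,
$$
D=\ep^4(\Delta Q-Q)+\ep^3(\ep^2\Delta+\Delta_y+\lambda)Z+\ep^4\big(\lambda U_{tt}Q-U^{ac}\nabla_a\nabla_cQ\big).
$$
Since $U^{ac}$ is divergence free, an integration by parts shows that $\Pi$ maps the last bracket to $b^*(U)Q$. This proves the other two formulas.

Each remainder is a finite sum of products to which Proposition~\ref{product} applies, multiplied by nonnegative powers of $\ep$. This gives the bounds on the derivatives.
\end{proof}

We invert the four linear operators by means of Section~\ref{lin}. Proposition~\ref{resolvent} is used with $B=A$ for $V$ and with $B=-\Delta_y-\lambda$ for $Z$. The latter is positive on odd functions orthogonal to $E$. For $Q$ we use \eqref{scalar}. Then \eqref{system} becomes $F_\ep(w)=0$, where
\begin{equation}\label{F0}
F_0(w)=\big(U-(-\Delta)^{-1}b(Q,Q),\ V,\ Q-(1-\Delta)^{-1}b^*(U)Q,\ Z\big)
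\end{equation}
and, on each bounded set $\mathcal B\subset\mathcal X$,
\begin{equation}\label{close}
\|F_\ep-F_0\|_{C^1(\mathcal B;\mathcal X)}\leq C\ep .
\end{equation}
The norm of $\mathcal X$ depends on $\ep$ only through $V$ and $Z$, on which $F_0$ is the identity. So all bounds on $F_0$ are independent of $\ep$.

\begin{prop}\label{geon}
Suppose that $F_\ep(w)=0$, $\|w\|_{\mathcal X}\leq C_0$ and $\|Q\|_{L^2}\geq1/C_0$. If $\ep$ is small in terms of $C_0$, then the metric \eqref{ansatz} is smooth, solves \eqref{vac} and satisfies {\rm(i)}, {\rm(ii)} and {\rm(iii)}.
\end{prop}

\begin{proof}
Smoothness follows from the ellipticity of \eqref{system}. Since $-\Delta U=b(Q,Q)+\ep R_1$ is bounded in $\HH_{13/4}$, \eqref{tail} gives
\begin{equation}\label{Utail}
\|U-c\jp X^{-1}\|_{\mathcal U_{5/4}}\leq C,\qquad c=\frac1{4\pi}\int b(Q,Q)\,dX+O(\ep).
\end{equation}
Together with \eqref{point} this proves (iii), with $2\mathfrak m_\ep=\ep c_{tt}$.

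We show that $W=0$. Let $\tilde\nabla$ be the connection of $G$. A direct computation gives $\dv_G\overline S=D\,d\psi=0$. The Bianchi identity applied to $\EE+S=0$ then yields
\begin{equation}\label{bianchi}
\Box_GW+\Ric(G)W=-\dv_G\overline{\mathcal K}.
\end{equation}
By the symmetries, $W$ is independent of $t$ and $W^t=0$. Hence $\tilde\nabla^IW^K\tilde\nabla_IW_K$ is comparable to $|\tilde\nabla W|^2$. Moreover $W$, $\tilde\nabla W$ and $\mathcal K$ are $O(|x|^{-2})$. So we may multiply \eqref{bianchi} by $W$ and integrate by parts over $\R^3\times M$, which gives
$$\int|\tilde\nabla W|^2\leq C\int\big(|\Ric(G)||W|^2+|\mathcal K||\tilde\nabla W|\big).$$
We have $2\Ric(G)=\mathcal L_WG+\mathcal K+S$, $|\mathcal K|\leq C|\Gamma||W|$ and $|W|\leq C|\Gamma|$. By \eqref{Utail} and \eqref{point},
$$|\Gamma|+|S|^{1/2}\leq C\ep^2\jp{\ep x}^{-1}\leq C\ep/|x| .$$
Hardy's inequality in $x$, applied to the $G$-length of $W$, now gives
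$$
\int|\tilde\nabla W|^2\leq C\int\Big(\ep\frac{|W|}{|x|}|\tilde\nabla W|+\ep^2\frac{|W|^2}{|x|^2}\Big)\leq C\ep\int|\tilde\nabla W|^2 .
$$
Thus $W=0$ and $\mathcal K=0$, and $\Ric(g)=0$ by Proposition~\ref{reduction}.

We turn to (i). The metric has period $2\pi/\omega$. The submanifolds $z=\mathrm{const}$ are totally geodesic, and their Ricci tensor $S/2$ is not zero. So $g$ is not flat. Suppose that $\zeta$ is a timelike Killing field on $\{|x|>R\}$. Then $\zeta^t$ does not vanish, and we may assume it is positive. Averaging over translations in $z$, we obtain a Killing field $\bar\zeta$ which is independent of $z$ and has $\bar\zeta^t>0$. The $dz\,dz$ components of its Killing equation read $\bar\zeta^I\partial_I\gamma=0$. By \eqref{trace},
$$0=S(\bar\zeta,\bar\zeta)\geq\omega^2\sinh^2\!\psi\,(\bar\zeta^t)^2,$$
so $\psi=0$ for $|x|>R$. But $D=0$ can be read as a linear elliptic equation for $\psi$ with smooth coefficients. Unique continuation \cite{Ar} gives $\psi\equiv0$, which contradicts $Q\neq0$.

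It remains to prove (ii). Since $|g-\hat g|\leq C\ep^2$, causal curves have bounded speed with respect to $t$, and the slices are Cauchy hypersurfaces. Let $p$ be the momentum along a geodesic. Its component $p_z$ is constant, and
$$\dot p_t=-\tfrac12(\partial_t\gamma^{-1})(p_z,p_z)$$
is bounded. Since $g^{-1}(p,p)$ is constant, $|p|\leq C(1+|p_t|)$. So the velocity grows at most linearly in the affine parameter, and the geodesic is complete.
\end{proof}

We now describe the solutions of the limit problem. Let
$$\kappa=\max_{|\xi|=1}|b(\xi,\xi)|^2>0,$$
and let $\Xi$ be the set of unit vectors of $E$ at which the maximum is attained. By the Lagrange multiplier rule,
\begin{equation}\label{lagrange}
b^*(b(\xi,\xi))\xi=\kappa\xi\qquad\text{for }\xi\in\Xi .
\end{equation}
Let $q$ be the positive radial ground state of the Choquard equation
$$-\Delta q+q=\kappa\Phi q,\qquad\Phi=(-\Delta)^{-1}q^2 .$$
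It is smooth and decays exponentially, together with its derivatives. We use two known facts. By Lieb \cite{Li} and a scaling argument, the minimizers of
\begin{equation}\label{quotient}
\|f\|_{H^1(\R^3)}^4\Big/\int f^2(-\Delta)^{-1}f^2
\end{equation}
are the nonzero multiples of translates of $q$. By Lenzmann \cite{Le}, the kernel in $L^2$ of
$$L_+f=(1-\Delta-\kappa\Phi)f-2\kappa q(-\Delta)^{-1}(qf)$$
is spanned by the $\partial_iq$. In particular $L_+$ is injective on radial functions.

For a unit vector $\xi\in E$ set $w_\xi=(\Phi\,b(\xi,\xi),0,q\xi,0)$. By \eqref{lagrange}, $F_0(w_\xi)=0$ when $\xi\in\Xi$. The derivative $F_0'(w_\xi)$ is the identity plus a compact operator. Indeed, the maps
$$\dot Q\mapsto q\dot Q\in\HH_{11/4},\qquad\dot U\mapsto q\dot U\in\HH_{5/2},\qquad\dot Q\mapsto\Phi\dot Q\in\HH_{5/2}$$
have derivatives and decay to spare, so they are compact by Rellich's theorem.

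\medskip
{\bf Proof of Theorem \ref{torus}.}
Take $M=\T$ and $\sigma(y)=-y$. Then $\lambda=1$, and $E$ is spanned by $\xi=\pi^{-1/2}\sin y$, which lies in $\Xi$. If $F_0'(w_\xi)\dot w=0$, then $\dot V=\dot Z=0$, $\dot Q=f\xi$ with $f$ radial, and $\dot U=2(-\Delta)^{-1}(qf)\,b(\xi,\xi)$. The third component of the equation becomes $L_+f=0$. Hence $\dot w=0$, and $F_0'(w_\xi)$ is invertible. By \eqref{close}, the map
\begin{equation}\label{newton}
w\mapsto w-F_0'(w_\xi)^{-1}F_\ep(w)
\end{equation}
has Lipschitz constant at most $C(r+\ep)$ on the ball of radius $r\leq1$ about $w_\xi$, and it moves $w_\xi$ by at most $C\ep$. For small $r$ and $\ep\ll r$ it is a contraction of this ball. Its fixed point satisfies the hypotheses of Proposition~\ref{geon}, which gives \eqref{vac}, (i), (ii) and (iii).

On the circle $G_u$ does not depend on $y$. By \eqref{Utail}, $\nabla g_\ep$ is therefore the sum of $\ep^3\partial_XU$ and a term in $\ep^2\HH_{5/2}$. The same bounds hold after applying $\nabla'^j$. For $\theta<1/2$ the function $\jp X^{\theta-2}$ is in $L^2(\R^3)$, so
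$$\|\jp X^{\theta+|\alpha|}\partial_X^\alpha\nabla'^j\nabla g_\ep\|_{L^2(dX\,dy)}\leq C_\theta\ep^2 .$$
Since $\jp x\leq\ep^{-1}\jp X$, $\partial_x=\ep\partial_X$ and $dx=\ep^{-3}dX$, this is \eqref{small}. \qed

\section{Proof of Theorem \ref{curved}}\label{sec4}
We first check the hypotheses of Section~\ref{sec3}. A metric with a parallel spinor is Ricci-flat, and $\Delta_L\geq0$ by \cite[Theorem 1.1]{DWW}. This gives (H1).

By \cite{No} and \cite[Corollary 4]{AKWW}, the Ricci-flat metrics near $k$ in a slice to the action of the diffeomorphisms form a smooth manifold, with tangent space $\ker\Delta_L$ at $k$. The slice is invariant under the isometries of $k$. The fixed points of $\sigma$ therefore form a smooth family $k'_\phi=k+\phi+O(|\phi|^2)$, $\phi\in\NN_0$.

We look for a harmonic map $\exp Y:(M,k'_\phi)\to(M,k)$, where $Y$ is a small $\sigma$-invariant vector field. At $(Y,\phi)=(0,0)$ the derivative of the tension field in $Y$ is $-\nabla^*\nabla$, which is invertible on invariant fields by (H1). Its derivative in $\phi$ is $\frac12d\tr\phi-\dv\phi=0$. The implicit function theorem and elliptic regularity give a smooth solution $Y=O(|\phi|^2)$. The metrics $k_\phi=(\exp Y)_*k'_\phi$ then satisfy (H2).

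By Proposition~\ref{geon}, it is enough to find a zero of $F_\ep$ close to some $w_\xi$. If $\dim E>1$, the derivative $F_0'(w_\xi)$ need not be invertible. So we first solve the equation up to a multiplier $\mu\in E$. For a unit vector $\xi\in E$, consider
\begin{equation}\label{modified}
F_\ep(w)=\big(0,0,(1-\Delta)^{-1}q\mu,0\big),\qquad\jp{\mu,\xi}=0,\qquad\int qQ\,dX\in\R\xi .
\end{equation}
The first equation means that
\begin{equation}\label{meaning}
\EE+S=0,\qquad D=-\ep^4q(X)\mu(y).
\end{equation}
Let $\mathcal O_\delta$ be the open $\delta$-neighbourhood of $\Xi$ in the unit sphere of $E$.

\begin{prop}\label{LS}
There is $\delta>0$ such that, for all small $\ep\geq0$ and all $\xi\in\mathcal O_{2\delta}$, the system \eqref{modified} has a unique solution $(w_\ep(\xi),\mu_\ep(\xi))$ in a fixed small ball about $(w_\xi,0)$. It is $C^1$ in $\xi$ with uniformly bounded derivative, and it differs from $(w_0(\xi),\mu_0(\xi))$ by $O(\ep)$.
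\end{prop}

\begin{proof}
Write the last two conditions as one equation in $E$, namely $\jp{\mu,\xi}\xi+\Pi_\xi^\perp\int qQ=0$, where $\Pi_\xi^\perp$ is the projection onto $\xi^\perp$. For $\ep=0$ and $\xi\in\Xi$, the pair $(w_\xi,0)$ is a solution, and the linearized system there is the identity plus a compact operator. We show that it is injective.

Let $(\dot w,\dot\mu)$ be in its kernel. Then $\dot V=\dot Z=0$ and $\dot U=2(-\Delta)^{-1}(q\,b(\xi,\dot Q))$. Define symmetric operators on $E$ by
$$\jp{B_1\eta,\eta'}=\jp{b(\xi,\xi),b(\eta,\eta')},\qquad\jp{B_2\eta,\eta'}=\jp{b(\xi,\eta),b(\xi,\eta')} .$$
The remaining equations are
\begin{equation}\label{kernel}
(1-\Delta-\Phi B_1)\dot Q-2q(-\Delta)^{-1}(qB_2\dot Q)=q\dot\mu,\qquad\dot\mu\perp\xi,\qquad\int q\dot Q\in\R\xi .
\end{equation}
By \eqref{lagrange}, $B_1\xi=B_2\xi=\kappa\xi$. So the $\xi$ component of $\dot Q$ is a radial element of $\ker L_+$, and it vanishes. Hence $\dot Q$ takes values in $\xi^\perp$, and $\int q\dot Q=0$.

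Clearly $B_2\geq0$. For $\eta\perp\xi$, we expand the inequality
$$|b(\xi+\tau\eta,\xi+\tau\eta)|^2\leq\kappa(1+\tau^2|\eta|^2)^2$$
to second order in $\tau$, and find that $B_1+2B_2\leq\kappa$ on $\xi^\perp$. Moreover
$$
\iint\frac{q(X)q(X')\jp{B_2\dot Q(X),\dot Q(X')}}{4\pi|X-X'|}\,dX\,dX'\leq\int\Phi\jp{B_2\dot Q,\dot Q}\,dX,
$$
by the inequality $2\jp{f,f'}\leq|f|^2+|f'|^2$ with $f=q(X')B_2^{1/2}\dot Q(X)$ and $f'=q(X)B_2^{1/2}\dot Q(X')$. Pairing \eqref{kernel} with $\dot Q$, we obtain
$$\int\jp{(1-\Delta-\kappa\Phi)\dot Q,\dot Q}\,dX\leq0 .$$
The Schr\"odinger operator $1-\Delta-\kappa\Phi$ annihilates the positive function $q$. It is therefore nonnegative, with kernel $\R q$. Since $\int q\dot Q=0$, we conclude that $\dot Q=0$, and then $\dot U=0$ and $\dot\mu=0$.

Since $\Xi$ is compact, the linearized system at $(w_\xi,0)$ has a uniformly bounded inverse for $\xi\in\mathcal O_{2\delta}$, if $\delta$ is small. The error of $(w_\xi,0)$ in \eqref{modified} is $O(\delta+\ep)$. The contraction argument used for \eqref{newton} now applies uniformly in $\xi$. The dependence on $\xi$ follows from the implicit function theorem, and the last assertion from \eqref{close}.
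\end{proof}

We write $\int qQ_\ep(\xi)\,dX=a_\ep(\xi)\xi$. If the ball is small enough, then $a_\ep\geq\frac12\int q^2$. It remains to choose $\xi$ so that $\mu_\ep(\xi)=0$. We may assume $\dim E>1$, since otherwise this is automatic. A dot now denotes the derivative along a unit tangent vector $\dot\xi$ to the sphere. Because $\mu_\ep\perp\xi$,
\begin{equation}\label{exact}
\int\jp{q\mu_\ep,\dot Q_\ep}\,dX=a_\ep\jp{\mu_\ep,\dot\xi} .
\end{equation}

\begin{prop}\label{energy}
For all small $\ep\geq0$ there is a $C^1$ function $j_\ep$ on $\mathcal O_{2\delta}$ such that
\begin{equation}\label{dj}
\big|dj_\ep(\xi)\dot\xi-a_\ep\jp{\mu_\ep(\xi),\dot\xi}\big|\leq C\ep|\mu_\ep(\xi)| .
\end{equation}
The function $j_0$ is constant on $\Xi$ and is strictly larger on $\mathcal O_{2\delta}\setminus\Xi$.
\end{prop}

\begin{proof}
Let $\ep>0$. Let $\Sigma_R(\xi)$ be the integral of $\Lambda$ over $\{|x|<R\}\times M$ at the solution $w_\ep(\xi)$. By \eqref{variation} and \eqref{meaning}, $\dot\Sigma_R$ is the integral of $\nu D\dot\psi$ plus a boundary term. Regard $\Lambda$ as a function of $u,v,\psi$ and their first derivatives. The boundary term is the flux through $\{|x|=R\}\times M$ of
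$$
\frac{\partial\Lambda}{\partial(\partial_iu)}\dot u+\frac{\partial\Lambda}{\partial(\partial_iv)}\dot v+\frac{\partial\Lambda}{\partial(\partial_i\psi)}\dot\psi .
$$
When $v$ and $\nabla v$ vanish, $\Lambda$ is even in $\partial_xu$, by the symmetry $x\mapsto-x$. Hence the coefficient of $\dot u$ is $O(|\partial_xu|+|v|+|\nabla v|)=O(R^{-7/4})$, while $\dot u=O(R^{-3/4})$. The other two coefficients are bounded, and $\dot v$ and $\dot\psi$ are $O(R^{-5/2})$. For fixed $\ep$ the flux is thus $O(R^{-1/2})$, uniformly in $\xi$.

It follows that $d\Sigma_R$ converges uniformly as $R\to\infty$. After subtracting a constant on each component of $\mathcal O_{2\delta}$, the functions $-\ep^{-3}\Sigma_R$ therefore converge locally in $C^1$. Their limit $j_\ep$ satisfies
$$
dj_\ep(\xi)\dot\xi=-\ep^{-3}\iint\nu D\dot\psi\,dx\,dy=\iint\nu\,q\mu_\ep(\dot Q_\ep+\ep\dot Z_\ep)\,dX\,dy .
$$
Since $\nu=1+O(\ep^2)$, \eqref{dj} follows from \eqref{exact}.

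For $\ep=0$ we set $j_0(\xi)=\mathcal J(Q_0(\xi))$, where
$$
\mathcal J(Q)=\tfrac12\|Q\|_{H^1(\R^3;E)}^2-\tfrac14\mathcal D(Q),\qquad\mathcal D(Q)=\int\jp{b(Q,Q),(-\Delta)^{-1}b(Q,Q)}\,dX .
$$
By \eqref{F0} and \eqref{modified}, $\mathcal J'(Q_0)=q\mu_0$. So \eqref{dj} is \eqref{exact}. We also get $\mathcal J'(Q_0)Q_0=a_0\jp{\mu_0,\xi}=0$, and hence
$$j_0(\xi)=\|Q_0\|_{H^1}^4/4\mathcal D(Q_0).$$
With $f(X)=|Q_0(X)|$ we have
$$\|Q_0\|_{H^1}\geq\|f\|_{H^1},\qquad\mathcal D(Q_0)\leq\kappa\int f^2(-\Delta)^{-1}f^2 .$$
Thus $4\kappa j_0(\xi)$ is at least the minimum of \eqref{quotient}. Equality holds on $\Xi$, where $Q_0=q\xi$.

Suppose conversely that equality holds. Then $f$ minimizes \eqref{quotient}, so it is positive. Equality in the first inequality forces $Q_0/f$ to be a constant vector $\xi'$, and equality in the second forces $\xi'\in\Xi$. Since $\int qQ_0$ is a positive multiple of $\xi$, we get $\xi=\xi'\in\Xi$.
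\end{proof}

{\bf Proof of Theorem \ref{curved}.}
Fix $\xi_0\in\Xi$, and let $\mathcal O$ be the component of $\mathcal O_\delta$ which contains it. By \eqref{dj} and Proposition~\ref{LS}, $dj_\ep\to dj_0$ uniformly as $\ep\to0$. The closure of $\mathcal O$ is a compact subset of one component of $\mathcal O_{2\delta}$. Therefore
$$j_\ep-j_\ep(\xi_0)\longrightarrow j_0-j_0(\xi_0)\qquad\text{uniformly on }\overline{\mathcal O}.$$
The boundary of $\mathcal O$, if not empty, is a compact set disjoint from $\Xi$. By Proposition~\ref{energy} the limit has a positive minimum there. So for small $\ep$ the function $j_\ep$ attains its minimum over $\overline{\mathcal O}$ at an interior point $\xi$.

At this point $dj_\ep=0$. If $\mu_\ep(\xi)\neq0$, we take $\dot\xi=\mu_\ep/|\mu_\ep|$ in \eqref{dj} and obtain $a_\ep\leq C\ep$, which is false for small $\ep$. Hence $\mu_\ep(\xi)=0$ and $F_\ep(w_\ep(\xi))=0$. Proposition~\ref{geon} completes the proof. \qed

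\end{document}
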